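\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\JC}{\mathcal{J}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\AM}{\mathbb{A}}
\newcommand{\BM}{\mathbb{B}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\BS}{\mathsf{B}}
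\newcommand{\gf}{\mathfrak{g}}
\newcommand{\gt}{\widetilde{\mathfrak{g}}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HHH}{HHH}
\DeclareMathOperator{\SBim}{SBim}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\FHilb}{FHilb}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}

\begin{abstract}
We show that the homotopy category of type $A$ Soergel bimodules is a monoidal quotient of the category of equivariant coherent sheaves on the framed Steinberg variety. This gives the conjectured flattening functor from the affine Hecke category to the finite one. We use it to settle the Gorsky--Negu\c{t}--Rasmussen conjecture on the flag Hilbert scheme. As stated, the conjecture fails on two or more strands, because the category generated by the Jucys--Murphy braids is not commutative. It holds once the structure sheaf of the dg flag Hilbert scheme is replaced by a sheaf of Hochschild cochains with the same underlying complex.
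\end{abstract}

\title{Soergel bimodules and the flag Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The triply graded link homology of Khovanov and Rozansky \cite{KR} is obtained by applying a functor $\HHH$ to the Rouquier complex of a braid, an object of the homotopy category $\HC_n=K^b(\SBim_n)$ of Soergel bimodules \cite{Kh}. Hogancamp \cite{Hog} computed this homology for the $(n,nm)$ and $(n,nm\pm1)$ torus links. He found in it the higher $q,t$ Catalan polynomials, which count sections of line bundles on the punctual Hilbert scheme of the plane. Similar formulas are now known for all torus links and for other families \cite{HM,CGHM,KO}. The explanation offered in \cite[\S1.4]{Hog} comes from a conjecture of Gorsky, Negu\c{t} and Rasmussen about the category $\HC_n$ itself.

Let $V=\C^n$, and let $\BM\subset GL(V)$ be a Borel subgroup, with Lie algebra $\bo$ and nilradical $\nf$. The dg flag Hilbert scheme is
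\[
\FHilb_n^{dg}=\{(X,Y,v)\in\bo\times\nf\times V \mid [X,Y]=0,\ v\text{ is cyclic}\}/\BM ,
\]
where the equation $[X,Y]=0$ is imposed in $\nf$ in the derived sense. It carries a tautological bundle $\TC$, filtered by line bundles $\LC_1,\dots,\LC_n$. Let $L_1,\dots,L_n\in\HC_n$ be the Rouquier complexes of the Jucys--Murphy braids. For $d\in\Z^n$ write $\LC^d=\bigotimes\LC_k^{d_k}$ and $L^d=\bigotimes L_k^{d_k}$.

\begin{conjecture}[{\cite[\S1]{GNR}}]\label{conj:GNR}
There is a pair of adjoint functors $\iota^*$, $\iota_*$ between the equivariant derived category of $\FHilb_n^{dg}$ and $\HC_n$. The functor $\iota^*$ is monoidal and fully faithful, it sends $\LC_k$ to $L_k$, and the projection formula holds. The homology $\HHH(C)$ is the cohomology of $\iota_*C\otimes\Lambda\TC^\vee$.
\end{conjecture}

Several numerical consequences of this conjecture are known (see \S\ref{subsec:earlier}), but to our knowledge the functors have not been constructed. In this paper we show that the conjecture is false as stated, and that it is true after one modification. The flag Hilbert scheme is a derived critical locus, so its structure sheaf is a complex of polyvector fields. This complex must be replaced by the corresponding complex $\AC$ of Hochschild cochains. Our main result is the following.

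\begin{theorem}\label{thm:main}
There is a sheaf of dg algebras $\AC$ on a smooth variety $\FM$ containing the flag Hilbert scheme, and there are exact functors
\[
\iota^*:\Perf(\AC)\to\HC_n,\qquad \iota_*:\HC_n\to D(\AC),
\]
with the following properties.
\begin{enumerate}
\item As a complex of sheaves, $\AC$ is quasi-isomorphic to $\OC_{\FHilb_n^{dg}}$.
\item The functor $\iota^*$ is fully faithful, is left adjoint to $\iota_*$, and sends $\LC^d\otimes\AC$ to $L^d$. It is monoidal for the convolution product on $\Perf(\AC)$, and the projection formula holds.
\item As complexes of sheaves, $\iota_*(L^d\otimes C)\cong\LC^d\otimes\iota_*C\cong\iota_*(C\otimes L^d)$.
\item For every $C\in\HC_n$ we have
\[
\HHH(C)\cong\bigoplus_{k=0}^n a^k\,H^*\big(\FM,\ \Lambda^k\TC^\vee\otimes\iota_*C\big).
\]
\end{enumerate}
\end{theorem}

We work over $\C$. As in \cite{Hog}, the variables $Q,A,T$ record the internal, Hochschild and homological degrees, and $q=Q^2$, $t=T^2Q^{-2}$, $a=AQ^{-2}$. The entries of $X$ and $Y$ have degrees $q$ and $t$. In particular the functions $Y$ have homological degree $2$.

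\subsection{The flattening functor}

Theorem \ref{thm:main} comes from a description of all of $\HC_n$. Let $\St$ be the Steinberg variety of triples $(X,F,F')$, where $X$ is an endomorphism of $V$ preserving the two complete flags $F$ and $F'$. Put
\[
\CC^0=D^b\Coh^{GL_n\times\C^\times}(\St),\qquad \CC=D^b\Coh^{GL_n\times\C^\times}(\St\times V).
\]
Both categories are monoidal under convolution. The first is the graded affine Hecke category in its coherent realization \cite{Bez}. In the second, the vector $v\in V$ defines a morphism $\one\to\LC_1$. Let $\NC\subset\CC$ be the thick two-sided ideal generated by its cone.

\begin{theorem}\label{thm:flat}
There is a fully faithful exact monoidal functor $\HC_n\to\CC$, and the composite $\HC_n\to\CC/\NC$ is an equivalence. Hence there is an exact monoidal functor
\[
\flat:\CC^0\longrightarrow\CC\longrightarrow\HC_n
\]
which is the identity on $\HC_n$ and sends $\LC_k$ to $L_k$.
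\end{theorem}

The functor $\flat$ lifts the projection from the affine Hecke algebra of $GL_n$ to the finite one. Its existence was conjectured by Elias \cite{Eli}, who called it flattening, and by Tolmachov \cite{Tol}. We also show that $\NC$ consists exactly of the unstable objects, so that $\HC_n$ is the full category of matrix factorizations on a smooth quasi-projective variety (Theorem \ref{thm:stable}).

The idea of the proof is short. Inverting $v$ imposes the relation $\LC_1=\one$, which defines the finite Hecke algebra as a quotient of the affine one. An estimate of torus weights shows that doing so creates no new morphisms between Soergel bimodules.

\subsection{The modification is necessary}

Let $\JC_n\subset\HC_n$ be the thick subcategory generated by the $L^d$ and their shifts.

\begin{theorem}\label{thm:noncomm}
For $n\ge2$ there are complexes $M,N\in\JC_n$, built from $\one$ and $L_2$ by mapping cones, such that $M\otimes N\not\simeq N\otimes M$. Consequently no full exact monoidal functor from a symmetric monoidal category to $\HC_n$ has $L_2$ and its shifts in its image.
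\end{theorem}

So Conjecture \ref{conj:GNR} cannot hold with the ordinary tensor product of sheaves. By Theorem \ref{thm:main}(1), its formula for the homology of Jucys--Murphy braids is unaffected:
\begin{equation}\label{eq:JM}
\HHH(L^d)\cong\bigoplus_k a^k\,H^*\big(\FHilb_n^{dg},\ \LC^d\otimes\Lambda^k\TC^\vee\big)\qquad(d\in\Z^n).
\end{equation}
This covers the braids $\FT_2^{m_2}\cdots\FT_n^{m_n}$ discussed in \cite[\S1.1]{Hog}.

\subsection{Combinatorial shadows}

In \cite{Hog}, a symmetric function $f$ is called a combinatorial shadow of $C$ if the Poincar\'e series of $\HHH(\FT_n^m\otimes C)$ is given by \eqref{eq:shadow} below for all $m\ge0$. Every complex has a shadow in the stable range.

\begin{corollary}\label{cor:shadow}
For each $C\in\HC_n$ there is a symmetric function $f$ of degree $n$, with coefficients in $\mathbb{Q}(Q,T)$, such that for $m\gg0$
\begin{equation}\label{eq:shadow}
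\mathcal{P}_{\FT_n^m\otimes C}=\sum_{k=0}^n\langle\nabla^mf,h_ke_{n-k}\rangle\,a^k .
\end{equation}
\end{corollary}

\subsection{Relation to earlier work}\label{subsec:earlier}

The closest work is that of Oblomkov and Rozansky. They introduced matrix factorizations on essentially the variety used in \S\ref{sec:flag}, defined a link homology from them, and showed that Jucys--Murphy braids act by line bundles \cite{OR1,OR2,OR3}. In \cite{OR4} they matched an additive subcategory of these factorizations with Soergel bimodules, and deduced that their invariant is Khovanov--Rozansky homology. Formula \eqref{eq:JM}, and the case of braids in Theorem \ref{thm:main}(4) and Corollary \ref{cor:shadow}, can be extracted from these papers, and we do not claim them as new. Ho and Li \cite{HoLi} related the trace of $\HC_n$ to the ordinary Hilbert scheme. Bezrukavnikov and Tolmachov \cite{BT} found objects representing the Hochschild degrees in a monodromic model. What is new here is the description of the whole monoidal category, the adjoint functors which result from it, and Theorem \ref{thm:noncomm}.

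Two parts of the flattening functor were known. Mackaay, Miemietz and Vaz \cite{MMV} defined a monoidal functor on the additive category of affine Soergel bimodules, and Tolmachov and Zhylinskyi \cite{TZ} obtained a partial categorification in the monodromic setting. The sheaves $\BS_i$ and the braid relation in \S\ref{sec:flat} are those of Bezrukavnikov and Riche \cite{BR}, and the embedding of Soergel bimodules is a form of a theorem in \cite{Bez}. We give a direct proof, in the style of the weight windows of \cite{HL}, because we need the stronger vanishing that it provides. That the monoidal structure on sheaves should be deformed in this kind of situation was predicted by Kapustin, Rozansky and Saulina \cite{KRS}.

We do not treat integer coefficients, or the conjectures of \cite{GNR} on categorified projectors.

\subsection{Outline of the paper}
In \S\ref{sec:background} we fix conventions and state the results that we quote. In \S\ref{sec:flat} we prove the weight estimate and Theorem \ref{thm:flat}. In \S\ref{sec:flag} we identify the ideal $\NC$ and prove Theorem \ref{thm:main} and Corollary \ref{cor:shadow}. Theorem \ref{thm:noncomm} is proved in \S\ref{sec:noncomm}, which depends only on \S\ref{subsec:soergel}.

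\section{Background}\label{sec:background}

Throughout, $\Hom$ denotes the direct sum of the morphism spaces over all internal and homological shifts. The subcategory \emph{generated} by a set of objects is the smallest one containing them that is closed under shifts, cones and summands. We write tensor and convolution products by juxtaposition.

\subsection{Soergel bimodules}\label{subsec:soergel}

Let $R=\C[x_1,\dots,x_n]$ with $\deg x_i=2$, and let $B_i=R\otimes_{R^{s_i}}R(1)$. The shift $(1)$ multiplies graded dimensions by $Q^{-1}$. The Rouquier complexes are
\[
\sigma_i=[B_i\to R(1)],\qquad\sigma_i^{-1}=[R(-1)\to B_i],
\]
with $B_i$ in homological degree $0$. We have $L_1=\one$, $L_{k+1}=\sigma_kL_k\sigma_k$ and $\FT_n=L_1\cdots L_n$. The homology $\HHH(C)$ is obtained by applying $\HH^k=\operatorname{Ext}^k_{R\otimes R}(R,-)$ to the terms of $C$ and taking homology. We write $\HC=\HC_n$.

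To a word $(i_1,\dots,i_r)$ attach Laurent polynomials $h_w(z)$, $w\in S_n$, as follows. For the empty word, $h_w=\delta_{w,e}$. Appending a letter $i$ replaces them by
\begin{equation}\label{eq:hecke}
h'_w=z\,h_w+h_{ws_i},\qquad h'_{ws_i}=h_w+z^{-1}h_{ws_i}\qquad(w<ws_i).
\end{equation}
The bimodules $B_i$ are self-dual. By Soergel's Hom formula \cite{Soe}, $\Hom(B_{i_1}\cdots B_{i_r},R)$ is a free $R$-module of graded rank $h_e(Q)$.

We also use relative Serre duality \cite{GHMN}. The inclusion into $\HC$ of the subcategory generated by products of $B_1,\dots,B_{n-2}$ has a right adjoint $\pi^-$ and a left adjoint $\pi^+$. Both take Soergel bimodules to Soergel bimodules, and $\pi^-(C)\simeq\pi^+(L_nC)$ up to an internal shift.

\begin{lemma}\label{lem:pure}
Let $M$ be a Soergel bimodule, let $I\subset\{1,\dots,n\}$, and put $L_I=\prod_{i\in I}L_i$. Then $\Hom(L_I,M)$ is concentrated in homological degree $0$.
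\end{lemma}
\begin{proof}
If $n\notin I$, this space is $\Hom(L_I,\pi^-M)$. If $n\in I$, it is
\[
\Hom(L_{I\setminus n},\pi^-(L_n^{-1}M))\cong\Hom(L_{I\setminus n},\pi^+M).
\]
Now use induction on $n$. The variable $x_n$ only contributes a tensor factor $\C[x_n]$.
\end{proof}

\subsection{The Steinberg variety}

Let $G=GL(V)$ and $\gf=\operatorname{End}(V)$. Let $\BC$ be the variety of flags $V=F_0\supset F_1\supset\dots\supset F_n=0$, and put $\LC_k=F_{k-1}/F_k$. Write $\bo_F\supset\nf_F$ for the Borel subalgebra of $F$ and its nilradical. Let $\gt=\{(F,X)\mid X\in\bo_F\}$, and let $x_k$ be the eigenvalue of $X$ on $\LC_k$. All sheaves are $G$-equivariant and graded, with the entries of $X$ in degree $2$. All functors on sheaves are derived.

The variety $\St=\gt\times_\gf\gt$ is cut out in $\gt\times\gt$ by the regular section $X-X'$. Convolution makes $\CC^0$ and $\CC$ into monoidal stable $\infty$-categories \cite{BZNP}, and the pullback $\CC^0\to\CC$ is monoidal. Pushforward $\delta_*$ along the diagonal is monoidal, and we write $\LC_k$ for $\delta_*\LC_k$. Left and right multiplication by $\LC_k$ are the tensor products with the line bundles $\LC_k$ and $\LC_k'$ of the first and second flag. In particular $\det=\LC_1\cdots\LC_n$ is central.

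Let $p_i:\BC\to\BC_i$ be the $\mathbb{P}^1$-bundle which forgets $F_i$. Its relative cotangent bundle is $\Omega_i=\LC_i^{-1}\LC_{i+1}$. Let $\pi_i:\gt\to\gt_i$ be the corresponding map of varieties of pairs. Then
\begin{equation}\label{eq:divisor}
\gt\subset\gt_i\times_{\BC_i}\BC\quad\text{is the zero locus of a section of }\Omega_i^{-1}(2).
\end{equation}
By adjunction, $\pi_i^!=\pi_i^*(2)$. Define
\[
\St_i=\gt\times_{\gt_i}\gt,\qquad\BS_i=\OC_{\St_i}(1).
\]
By base change, $M\BS_i=\pi_i^*\pi_{i*}M(1)$, where $\pi_i$ acts on the second flag. Therefore
\begin{equation}\label{eq:selfadj}
\Hom(M,N\BS_i)\cong\Hom(M\BS_i,N).
\end{equation}
We call a product of the $\BS_i$ a \emph{Bott--Samelson sheaf}.

\subsection{Matrix factorizations}\label{subsec:MF}

Let a reductive group act on a smooth quasi-projective variety $S$, and let $Z\subset S$ be the zero locus of an invariant regular section $s$ of an equivariant vector bundle $E$. On the total space of $E^\vee$ consider the function $W=\langle s,Y\rangle$, and give the fiber coordinates $Y$ homological degree $2$. Let $\MF$ denote the derived category of graded equivariant coherent sheaves with an operator $d$ of homological degree $1$ such that $d^2=W$. We use Koszul duality \cite{Isik,Shi,Hir}: the functor
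\[
\kappa:D^b\Coh(Z)\to\MF(E^\vee,W),\qquad M\mapsto M\otimes\Sym E,
\]
is an equivalence, and it commutes with tensor products by vector bundles on $S$. For two factorizations, $\sHom$ is a complex whose cohomology is coherent and is killed by the partial derivatives of $W$.

\section{The flattening functor}\label{sec:flat}

\subsection{A bound on weights}

Let $\BM$ be the stabilizer of the standard flag, and let $\epsilon_k$ be the character by which its maximal torus acts on $\LC_k$. Call $\epsilon_i-\epsilon_j$ positive for $i<j$, and write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive roots. The weights of $\nf$ are the negative roots, and those of $\C[\bo]$ are $\ge0$.

\begin{proposition}\label{prop:weights}
Let $M=\BS_{i_1}\cdots\BS_{i_r}\in\CC^0$ and $\lambda\in\Z^n$.
\begin{enumerate}
\item $\Hom(M,\LC^\lambda)=0$ unless $\lambda\le0$.
\item $\Hom(M,\one)$ lies in homological degree $0$, and is a free $R$-module of graded rank $h_e(Q)$.
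\end{enumerate}
\end{proposition}

Fix the first flag to be the standard one. Then $\CC^0$ becomes the category of graded $\BM$-equivariant complexes on
\[
Z=\{(X,F')\in\bo\times\BC\mid X\in\bo_{F'}\}.
\]
For $M\in\CC^0$ let $\overline M$ be the complex on $\BC$ obtained by pushing $M$ forward to $\bo\times\BC$ and restricting to $X=0$. By \eqref{eq:divisor} there is a distinguished triangle
\begin{equation}\label{eq:triangle}
p_i^*p_{i*}\overline M(1)\longrightarrow\overline{M\BS_i}\longrightarrow\Omega_i\otimes p_i^*p_{i*}\overline M(-1)[1].
\end{equation}
The torus fixed points of $\BC$ are indexed by $w\in S_n$, with $\LC_k|_w=\epsilon_{w(k)}$. Let $m_w$ be the sum of the positive roots that occur in the cotangent space at $w$. Then $m_e=0$. If $w<ws_i$ and $\beta=\epsilon_{w(i)}-\epsilon_{w(i+1)}$, then $\beta$ is positive and
\[
\Omega_i|_w=-\beta,\qquad\Omega_i|_{ws_i}=\beta,\qquad m_{ws_i}=m_w+\beta .
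\]

\begin{lemma}\label{lem:fibers}
Let $M$ be a Bott--Samelson sheaf. All weights of the derived fiber of $\overline M$ at $w$ are $\le m_w$. The part $E_w$ of weight $m_w$ lies in homological degree $-\ell(w)$, and has graded dimension $e_w=Q^{\ell(w)}h_w(Q^{-1})$.
\end{lemma}

\begin{proof}
If $M=\one$ then $\overline M$ is the skyscraper at $e$. Its derived fiber is the exterior algebra on $\nf$, so the claim holds. Assume it for $M$, and fix $w<ws$ with $s=s_i$. Let $C\cong\mathbb{P}^1$ be the fiber of $p_i$ through $w$ and $ws$. The fiber of $p_i^*p_{i*}\overline M$ at either point is $\Gamma=R\Gamma(C,\overline M|_C)$. Consider the triangle
\[
R\Gamma_{\{ws\}}(C,\overline M|_C)\to\Gamma\to R\Gamma(C\setminus\{ws\},\overline M|_C).
\]
Take minimal equivariant free resolutions on the two affine charts of $C$. The right-hand term is then computed by $\overline M_w\otimes\C[u]$, where $u$ has weight $-\beta$. The left-hand term is computed by $\overline M_{ws}\otimes u\,\C[u][-1]$. So all weights of $\Gamma$ are $\le m_w$, and the part $E$ of weight $m_w$ fits into a triangle
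\[
E_{ws}[-1]\to E\to E_w .
\]
Hence $E$ lies in degree $-\ell(w)$ and has graded dimension $e_w+e_{ws}$.

Now apply \eqref{eq:triangle}. At $w$, the third term has weights $\le m_w-\beta$, so the top weight part for $M\BS_i$ is $E(1)$. At $ws$, the first term has weights $\le m_{ws}-\beta$, so the top weight part is $E(-1)[1]$. This proves the bound and the statement about homological degrees. It also gives
\[
e'_w=Q^{-1}(e_w+e_{ws}),\qquad e'_{ws}=Q\,(e_w+e_{ws}),
\]
which is \eqref{eq:hecke}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
Let $U$ be the derived fiber of $M$, as a complex on $Z$, at the point $(0,e)$. The variety $Z$ is cut out in $\bo\times\BC$ by a regular section of $\gf/\bo_{F'}$, and the dual of this bundle has fiber $\nf$ at that point. The Eisenbud--Shamash resolution \cite{Eis} gives a spectral sequence from $\overline M_e\otimes\Sym(\nf[2])$ to $U$. By Lemma \ref{lem:fibers} the weights of $U$ are $\le0$, and its weight zero part is $E_e$.

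The diagonal is the map $\delta:\bo\to Z$, $X\mapsto(X,e)$. We have
\[
\Hom(M,\LC^\lambda)=H^*\big(\BM,\ D\otimes\lambda\big),\qquad D=R\Hom_{\C[\bo]}(\delta^*M,\C[\bo]).
\]
A minimal torus-equivariant resolution of $\delta^*M$ shows that $D$ is computed by $U^\vee\otimes\C[\bo]$, whose weights are $\ge0$. The cohomology of $\BM$ is computed by the weight zero part of $\Lambda\nf^\vee\otimes D\otimes\lambda$. This part vanishes unless $\lambda\le0$. For $\lambda=0$ it is $E_e^\vee\otimes R$.
\end{proof}

\subsection{Soergel bimodules as sheaves}

\begin{proposition}\label{prop:embed}
There is a fully faithful exact monoidal functor $\HC\to\CC^0$ with $B_i\mapsto\BS_i$. Its composite with $\CC^0\to\CC$ is also fully faithful.
\end{proposition}

\begin{proof}
The center of $G$ acts trivially on Bott--Samelson sheaves and nontrivially on $\Sym^kV^\vee$ for $k>0$. So morphisms between these sheaves are the same in $\CC^0$ and in $\CC$. By \eqref{eq:selfadj} and Proposition \ref{prop:weights}, each such morphism space lies in homological degree $0$. It is a free $R$-module, of the same graded rank as the corresponding space of bimodule maps.

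Consider the open set where $v$ is cyclic for $X$. There $G$ acts freely, and the quotients of $\gf\times V$, $\gt_i\times V$ and $\gt\times V$ are the spectra of $R^{S_n}$, $R^{s_i}$ and $R$. Restriction to this open set is a monoidal functor which sends $\BS_i$ to $B_i$. Over the regular semisimple locus, Bott--Samelson sheaves are vector bundles on a smooth variety. So a morphism whose restriction vanishes is killed by a power of the discriminant, and by freeness it is zero. Thus restriction is injective on morphisms, and comparing graded ranks shows that it is bijective.

The sums of summands of internal shifts of Bott--Samelson sheaves therefore form an ordinary monoidal category equivalent to $\SBim_n$. The functor $K^b$ is the stable envelope of an additive category, compatibly with monoidal structures \cite{LMRSW}. Hence the inclusion of $\SBim_n$ extends to an exact monoidal functor on $\HC$. It is fully faithful because it is so on generators, in all homological degrees.
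\end{proof}

From now on we regard $\HC$ as a subcategory of $\CC^0$ and of $\CC$.

\subsection{Relations}

\begin{lemma}\label{lem:braid}
We have $\sigma_i\LC_i\sigma_i\cong\LC_{i+1}$, and $\LC_j$ commutes with $\BS_i$ for $j\ne i,i+1$.
\end{lemma}

\begin{proof}
The second claim holds because $\LC_j=\LC_j'$ on $\St_i$. For the first, consider the smooth variety of triples $(X,F,F')$ with $X\in\bo_F$ and $p_iF=p_iF'$. The diagonal is the zero locus of the natural map $u:\LC_{i+1}\to\LC_i'$. By \eqref{eq:divisor}, $\St_i$ is the zero locus of a section of $\LC_i'\LC_{i+1}'^{-1}(2)$. This section vanishes on the diagonal, so it equals $uf$ for a section $f$ of $\LC_{i+1}\LC_{i+1}'^{-1}(2)$. With $Z_i=\{f=0\}$ we get exact sequences
\[
0\to\one(-2)\xrightarrow{\,f\,}\OC_{\St_i}\to\OC_{Z_i}\to0,\qquad
0\to\LC_{i+1}\OC_{Z_i}\LC_i^{-1}\xrightarrow{\,u\,}\OC_{\St_i}\to\one\to0 .
\]
The two maps involving $\one$ are nonzero and lie in one-dimensional spaces. So up to scalars they are the differentials of $\sigma_i^{-1}$ and $\sigma_i$. Hence $\sigma_i^{-1}\cong\OC_{Z_i}(1)$ and $\sigma_i\cong\LC_{i+1}\sigma_i^{-1}\LC_i^{-1}$.
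\end{proof}

\begin{lemma}\label{lem:generate}
The objects $H\LC^\lambda$, with $H\in\HC$ and $\lambda\in\Z^n$, generate $\CC$.
\end{lemma}

\begin{proof}
Stratify $\St\times V$ by the relative position $w$ of the two flags. The stratum $S_w$ is a vector bundle over the quotient of $G$ by a connected solvable subgroup containing a maximal torus. So its equivariant derived category is generated by the line bundles $\LC'^\lambda$.

Take a reduced word for $w$. Its Bott--Samelson sheaf is supported on the strata indexed by $w'\le w$. Over $S_w$, the gallery of flags of this type from $F$ to $F'$ is unique. The $\ell(w)$ linear conditions that $X\in\bo_F$ preserve the gallery cut out $\bo_F\cap\bo_{F'}$, which has codimension $\ell(w)$. So away from the smaller strata the sheaf is a shift of $\OC_{S_w}$. The lemma follows by induction on closed unions of strata.
\end{proof}

\subsection{The quotient}

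Let $K$ be the cone of $v:\one\to\LC_1$. Let $\CC_+\subset\CC$ be the subcategory generated by all products of the $\BS_i$ and the $\LC_j$, with no inverses allowed. Let $\NC_+\subset\CC_+$ be the thick two-sided ideal of $\CC_+$ generated by $K$.

\begin{proposition}\label{prop:sod}
We have $\Hom(\HC,\NC_+)=0$. Every $M\in\CC_+$ fits into a triangle $H\to M\to N$ with $H\in\HC$ and $N\in\NC_+$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:braid},
\[
\LC_i\sigma_i\cong\sigma_i^{-1}\LC_{i+1},\qquad\LC_{i+1}\sigma_i^{-1}\cong\sigma_i\LC_i .
\]
The object $\BS_i$ is an extension of shifts of $\one$ and $\sigma_i$, and also of shifts of $\one$ and $\sigma_i^{-1}$. So we can move any $\LC_j$ past any $\BS_i$ in either direction, at the cost of taking cones and changing $j$. By induction, $\CC_+$ is generated by the objects $H\LC^d$ with $H\in\HC$ and $d\in\Z_{\ge0}^n$. It is also generated by the objects $\LC^dH$.

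Since $K$ commutes with line bundles, $\NC_+$ is generated by the objects $HK\LC^dH'$ with $d\in\Z^n_{\ge0}$. Objects of $\HC$ have duals in $\HC$. So the first claim reduces to
\[
\Hom_\CC(M,K\LC^d)=0\qquad\text{for Bott--Samelson sheaves }M.
\]
The sheaf $K$ is the restriction of $\LC_1$ to the locus $v\in F_1$ in the diagonal. Pushing forward along $V$, the space above becomes
\[
\Hom_{\CC^0}\big(M,\ \LC_1\LC^d\otimes\Sym F_1^\vee\big).
\]
Each graded piece of the second argument is filtered by line bundles $\LC^\lambda$ with $\lambda_1=d_1+1>0$. But $\lambda\le0$ implies $\lambda_1\le0$. So the space vanishes by Proposition \ref{prop:weights}(1).

Given this orthogonality, the objects which admit a triangle as stated form a thick subcategory. Multiplying $v$ on both sides by $\sigma_1$, then by $\sigma_2$, and so on, gives maps $L_k\to\LC_k$ with cones in $\NC_+$. Products of these give maps $HL^d\to H\LC^d$ with cones in $\NC_+$. So every generator of $\CC_+$ admits such a triangle.
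\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
By Proposition \ref{prop:sod}, $\HC\to\CC_+/\NC_+$ is a monoidal equivalence. It identifies $\LC_k$ with $L_k$, and hence $\det$ with the invertible object $\FT_n$.

By Lemma \ref{lem:generate}, $\CC$ is the increasing union of the categories $\CC_k=\CC_+\det^{-k}$. Since $\det$ is central, $\NC$ is the union of the categories $\NC_k=\NC_+\det^{-k}$. The composite
\[
\CC_+/\NC_+\longrightarrow\CC_k/\NC_k\xrightarrow{\ \det^k\ }\CC_+/\NC_+
\]
is multiplication by $\FT_n^k$. The composite and the second arrow are equivalences, so the first arrow is one as well. A morphism in a Verdier quotient, or a relation between morphisms, involves only finitely many objects. Hence $\CC_+/\NC_+\to\CC/\NC$ is an equivalence.
\end{proof}

We also write $\flat$ for the quotient functor $\CC\to\HC$. Proposition \ref{prop:sod} gives
\begin{equation}\label{eq:window}
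\Hom_\CC(H,N)\cong\Hom_\HC(H,\flat N)\qquad(H\in\HC,\ N\in\CC_+).
\end{equation}
It follows that for any $M,N\in\CC$,
\begin{equation}\label{eq:large1}
\Hom_\CC(M,N{\det}^k)\cong\Hom_\HC\big(\flat M,\flat(N{\det}^k)\big)\qquad(k\gg0).
\end{equation}
Indeed, this is \eqref{eq:window} when $M=H\LC^\lambda$, and the objects $M$ for which it holds form a thick subcategory.

\section{The flag Hilbert scheme}\label{sec:flag}

\subsection{The stable locus}

Apply \S\ref{subsec:MF} to the section $X-X'$ on $\gt\times\gt\times V$. We obtain an equivalence $\kappa:\CC\to\MF(\MM)$, where
\[
\MM=\gt\times\gt\times\gf\times V\ni(F,X,F',X',Y,v),\qquad W=\tr\big(Y(X-X')\big),
\]
and the entries of $Y$ have degree $t$. Differentiating $W$ in $Y$, and along the action of $\gf$ on the first copy of $\gt$, shows that
\begin{equation}\label{eq:crit}
X=X'\quad\text{and}\quad[X,Y]=0\quad\text{on the critical locus of }W.
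\end{equation}

Let $\AM=\gf\times\gf\times V$ be the space of triples $(X,Y,v)$. Call a triple \emph{stable} if $\C\langle X,Y\rangle v=V$, and let $\MM^\st$ be the preimage of the stable triples. This is the GIT semistability condition for the character $\det$, and $G$ acts freely on $\AM^\st$. Write $\Hom_\st$ for morphisms between restrictions to $\MM^\st$.

\begin{theorem}\label{thm:stable}
An object $M\in\CC$ lies in $\NC$ if and only if $\kappa M$ vanishes on $\MM^\st$. The induced functor $\HC\simeq\CC/\NC\to\MF(\MM^\st)$ is an equivalence.
\end{theorem}

\begin{proof}
For $M,N\in\CC$ let $E(M,N)=H^*(\MM,\sHom(\kappa M,\kappa N))$, where we do not take $G$-invariants. The locus $X=X'$ is proper over $\AM$. So $E(M,N)$ is a finitely generated equivariant $\C[\AM]$-module, and
\[
\Hom_\CC(M,N{\det}^k)=(E(M,N)\otimes{\det}^k)^G .
\]
The sum of these spaces over $k\ge0$ is a finitely generated module over the ring of semi-invariants, whose Proj is $\AM^\st/G$. Serre's theorems give two facts. First,
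\begin{equation}\label{eq:large2}
\Hom_\CC(M,N{\det}^k)\cong\Hom_\st(M,N{\det}^k)\qquad(k\gg0).
\end{equation}
Second, if these spaces vanish for $k\gg0$, then $E(M,N)$ vanishes on $\AM^\st$, and so $\Hom_\st(M,N)=0$.

Suppose $M\in\NC$. By \eqref{eq:large1}, $\Hom_\CC(M,M\det^k)=0$ for $k\gg0$. Hence $\Hom_\st(M,M)=0$, and $\kappa M$ vanishes on $\MM^\st$. Conversely, suppose it vanishes there. By \eqref{eq:large1} and \eqref{eq:large2}, for $k\gg0$ there are no morphisms to $\flat(M)\FT_n^k$ from the finitely many indecomposable Soergel bimodules. So $\flat M=0$.

We thus have a functor $\HC\to\MF(\MM^\st)$, and a comparison map
\[
\Hom_\HC(\flat M,\flat N)\to\Hom_\st(M,N).
\]
It is an isomorphism when $N$ is replaced by $N\det^k$ with $k\ge k_0$, for some $k_0$. The unstable triples are the common zeros of finitely many sections $\det(m_1v,\dots,m_nv)$ of $\det$, where the $m_j$ are words in $X$ and $Y$. Tensor $\kappa N$ with the Koszul complex of their $k_0$-th powers. The result vanishes on $\MM^\st$, so it comes from an object of $\NC$. It has a finite filtration in which one subquotient is $N$, and the others are shifts of $N\det^k$ with $k\ge k_0$. By the five lemma, the comparison map is an isomorphism for $N$.

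Finally, every coherent factorization on $\MM^\st$ extends to $\MM$. Indeed its direct image is a union of equivariant coherent subsheaves stable under $d$.
\end{proof}

In particular, convolution descends to $\MF(\MM^\st)$, and the equivalence is monoidal.

\subsection{The adjoint functors}

Let $\FM=(\gt\times\gf\times V)^\st/G$. This is a smooth quasi-projective variety, and $V$ descends to the bundle $\TC$. Let $p:\MM^\st/G\to\FM$ be the map which forgets $(F',X')$, and let $i$ be its diagonal section. Then $\kappa(\one)=i_*\OC$. For $C\in\HC$ define
\[
\iota_*C=p_*\sHom(\kappa\one,\kappa C)=i^!\kappa C,\qquad\AC=\iota_*\one .
\]
Thus $\AC$ is a sheaf of dg algebras on $\FM$, and $\iota_*C$ is a right $\AC$-module. Let $D(\AC)$ be the derived category of graded quasi-coherent $\AC$-modules. Since $\FM$ is open in the quotient of a vector space by $\BM$, the modules $\LC^d\otimes\AC$ are compact generators of $D(\AC)$. They generate $\Perf(\AC)$.

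\begin{proposition}\label{prop:HKR}
As a complex of $\OC_\FM$-modules, $\AC$ is quasi-isomorphic to $\OC_{\FHilb_n^{dg}}$.
\end{proposition}

\begin{proof}
Regard $\phi=\tr(XY)$ as a function on $\gt$ depending on the parameter $Y$, so that $W=\phi\otimes1-1\otimes\phi$. Let $\mathcal{K}$ be the complex of polyvector fields on $\gt$, with differential given by contraction with $d\phi$. It is the structure sheaf of the derived zero locus of $d\phi$. The cotangent bundle of $\gt$ is an extension of $\gf/\nf_F$ by $\nf_F$. The image of $d\phi$ in $\gf/\nf_F$ is the class of $Y$, which cuts out $\{Y\in\nf_F\}$ transversally. On that locus, $d\phi=\pm[X,Y]\in\nf_F$. Hence $\mathcal{K}\simeq\OC_{\FHilb_n^{dg}}$ on $\FM$.

The comparison $\AC\simeq\mathcal{K}$ is the Hochschild--Kostant--Rosenberg theorem for matrix factorizations (see \cite{LP}). We recall the maps, because we need them to be equivariant and $\OC$-linear. We work before removing the unstable points.

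Let $\mathrm{Bar}$ be the completed bar resolution of the diagonal in $\gt\times\gt$, tensored with $\C[Y,v]$. Add to its differential the alternating sum of the insertions of $\phi$. This makes it a factorization of $W$, with an augmentation to $\kappa\one$. The continuous maps from $\mathrm{Bar}$ to $\kappa\one$ form the complex $\mathcal{D}$ of polydifferential Hochschild cochains, with differential $b+[\phi,-]$.

Next let $I_0$ be a bounded equivariant injective resolution of the structure sheaf of the diagonal. A system of higher homotopies for $X-X'$, as in \cite{Eis}, makes $I=I_0[Y,v]$ into a factorization which resolves $\kappa\one$. We obtain equivariant chain maps, linear over the functions on the first factor:
\[
\mathcal{K}\longrightarrow\mathcal{D}\longrightarrow\sHom^{\mathrm{cont}}(\mathrm{Bar},I)\longleftarrow\sHom(\kappa\one,I).
\]
The first is antisymmetrization, which takes contraction with $d\phi$ to $[\phi,-]$. Modulo $Y$, all three are quasi-isomorphisms by \cite{Yek}. The complexes are bounded below and free over $\C[Y]$, and $Y$ has positive homological degree. So the maps are quasi-isomorphisms. The last complex computes $\AC$.
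\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)--(3)]
Part (1) is Proposition \ref{prop:HKR}. Under Theorem \ref{thm:stable}, left and right multiplication by $L^d$ become the tensor products with $\LC^d$ and $\LC'^d$. Both line bundles restrict to $\LC^d$ on the diagonal, which gives (3). The first is pulled back along $p$, so $\iota_*(L^dC)\cong\LC^d\otimes\iota_*C$ also as $\AC$-modules. By Theorem \ref{thm:stable},
\[
\Hom_\HC(L^d,C)=H^*(\FM,\LC^{-d}\otimes\iota_*C)=\Hom_\AC(\iota_*L^d,\iota_*C).
\]
It follows that $\Hom_\HC(J,C)=\Hom_\AC(\iota_*J,\iota_*C)$ for all $J\in\JC_n$ and $C\in\HC$. So $\iota_*$ restricts to an equivalence $\JC_n\to\Perf(\AC)$. Its inverse $\iota^*$ is fully faithful and left adjoint to $\iota_*$.

The same argument identifies $\Perf(\AC)$ with the subcategory of $\MF(\MM^\st)$ generated by the $i_*\LC^d$. This subcategory is closed under convolution and duals, and $\iota^*$ is monoidal by Theorem \ref{thm:stable}. Extend convolution to $D(\AC)$ by colimits. For $J,J_1,J_2\in\Perf(\AC)$ we have, naturally in $J$,
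\[
\Hom\big(J,\iota_*(\iota^*J_1\,C\,\iota^*J_2)\big)\cong\Hom\big(\iota^*(J_1^\vee J\,{}^\vee\!J_2),C\big)\cong\Hom\big(J,J_1\,\iota_*(C)\,J_2\big).
\]
This is the projection formula.
\end{proof}

\subsection{The Hochschild grading}

By Theorem \ref{thm:stable},
\[
H^*(\FM,\Lambda^k\TC^\vee\otimes\iota_*C)=\Hom_\HC(\Lambda_k,C),\qquad\text{where }\Lambda_k=\flat(\Lambda^kV\otimes\one).
\]
The object $\Lambda_k$ is filtered by the $L_I$ with $|I|=k$. By Lemma \ref{lem:pure}, if $M$ is a Soergel bimodule then $\Hom(\Lambda_k,M)$ lies in homological degree $0$.

\begin{proposition}\label{prop:HH}
For Soergel bimodules $M$ there is a natural isomorphism
\[
\HH^k(M)\cong\Hom(\Lambda_k,M)(2k).
\]
\end{proposition}

\begin{proof}
Let $\Kos$ be the Koszul complex on $\MM$ of the section $Yv$ of $V$. This section has degree $t$, so the terms of $\Kos$ are $\Lambda^kV^\vee(2k)[-k]$. We compute $h(M)=\Hom_\st(\kappa\one,\Kos\otimes\kappa M)$ in two ways.

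The $k$-th term of $\Kos$ contributes $\Hom(\Lambda_k,M)(2k)$, in homological degree $k$ only. The differentials of the resulting spectral sequence raise the homological degree and lower $k$, so they vanish. Hence the degree $k$ part of $h(M)$ is $\Hom(\Lambda_k,M)(2k)$.

On the other hand, by \eqref{eq:crit} the complex $\sHom(\kappa\one,\Kos\otimes\kappa M)$ is supported where $[X,Y]=0$ and $Yv=0$. At a stable point these equations force $Y=0$, and then $v$ is cyclic for $X$. So we may compute $h(M)$ over the open set $S_0\subset\gt\times\gt\times V$ where $v$ is cyclic for $X$.

On $S_0$ the complex $\Kos$ resolves the subbundle $\mathfrak{m}=\{Y\mid Yv=0\}$ of the trivial bundle $\gf$. So $h(M)$ is the space of morphisms between the restrictions of $\kappa\one$ and $\kappa M$ to $\mathfrak{m}$. The annihilator of $\mathfrak{m}$ under the trace form is $v\otimes V^\vee$. Put
\[
Z'=\{X-X'\in v\otimes V^\vee\}\subset S_0 .
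\]
If $X'=X+v\otimes\psi$, then $v$ is cyclic for $X'$ as well. The characteristic polynomial of $X'$ is
\[
\det(z-X)\,\big(1-\psi((z-X)^{-1}v)\big),
\]
and this gives an isomorphism from the space of all $\psi$ to the space of monic polynomials of degree $n$. Invariant flags of a cyclic operator correspond to orderings of its eigenvalues. Therefore $Z'/G=\Spec(R\otimes R)$, and $Z'$ has the expected codimension $n^2-n$ in $S_0$.

Now apply Koszul duality to the bundle $\mathfrak{m}$. The two restricted factorizations correspond to the sheaves $\one$ and $M$, regarded as sheaves on $Z'$. By the proof of Proposition \ref{prop:embed}, these are the bimodules $R$ and $M$. Hence $h(M)=\operatorname{Ext}^*_{R\otimes R}(R,M)$. Both computations are natural in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
Filter $C$ by its terms. The resulting spectral sequence for $\Hom(\Lambda_k,C)$ has a single nonzero row. By Proposition \ref{prop:HH} this row is the complex $\HH^k(C)(-2k)$. Since $a=AQ^{-2}$, the formula follows.
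\end{proof}

\subsection{Combinatorial shadows}

\begin{proof}[Proof of Corollary \ref{cor:shadow}]
By Theorem \ref{thm:main}(4) and \eqref{eq:large2}, for $m\gg0$ the coefficient of $a^k$ in $\mathcal{P}_{\FT_n^m\otimes C}$ is the graded dimension of
\[
(E(\one,C)\otimes\Lambda^kV^\vee\otimes{\det}^m)^G .
\]
By \eqref{eq:crit}, the sheaf on $\AM^\st/G$ defined by $E(\one,C)$ is supported on the commuting locus, which is $\Hilb_n(\C^2)$. So it has a finite filtration by graded coherent sheaves on the Hilbert scheme. Let $\mathcal{E}$ be their direct sum. For $m\gg0$ the graded dimension above is the equivariant Euler characteristic of $\mathcal{E}\otimes\Lambda^k\TC^\vee\otimes\OC(m)$.

Let $\chi_1,\dots,\chi_n$ be the weights of $\TC$ at the fixed point indexed by a partition $\mu$, and let $T_\mu$ be their product. The localization formula \cite[\S3]{Hai} gives
\[
\mathcal{P}_{\FT_n^m\otimes C}=\sum_{\mu}c_\mu\,T_\mu^m\prod_{j=1}^n(1+a\chi_j^{-1}),
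\]
with coefficients $c_\mu\in\mathbb{Q}(Q,T)$ independent of $m$. The modified Macdonald polynomials satisfy $\nabla\tilde H_\mu=T_\mu\tilde H_\mu$ and
\[
\sum_k\langle\tilde H_\mu,h_ke_{n-k}\rangle a^k=\prod_j(\chi_j+a).
\]
So we can take $f=\sum_\mu c_\mu T_\mu^{-1}\tilde H_\mu$.
\end{proof}

\section{Two complexes which do not commute}\label{sec:noncomm}

\begin{proof}[Proof of Theorem \ref{thm:noncomm}]
Let $B=B_1$. Write $x_1$ and $x_1'$ for left and right multiplication by $x_1$, and put $\partial=x_1-x_1'$. The minimal complex of $L_2=\sigma_1^2$ is
\[
B(-1)\xrightarrow{\ \partial\ }B(1)\longrightarrow R(2).
\]
The cone of the inclusion of its last term is $P=[B(-1)\xrightarrow{\partial}B(1)]$. The identity of $B(-1)$ defines a chain map $P\to P(-2)[1]$. By Gaussian elimination, its cone is a shift of
\[
N=\big[B(-3)\xrightarrow{\ \partial^2\ }B(1)\big].
\]
Let $M=[R(-2)\xrightarrow{x_1}R]$. Both $M$ and $N$ lie in $\JC_n$.

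Left multiplication by $x_1$ is null-homotopic on $M$, and hence on $M\otimes N$. The top homology bimodule of $N\otimes M$ is a shift of $B/(x_1',\partial^2)$. The elements $1$ and $x_1$ form a basis of $B$ as a right $R$-module, and $\partial^2$ has larger degree than $x_1$. So left multiplication by $x_1$ is nonzero on this quotient. Therefore $M\otimes N\not\simeq N\otimes M$.

The essential image of a full exact functor is closed under cones. If the functor is monoidal and its source is symmetric, then any two objects in the image commute. This proves the second statement.
\end{proof}

\begin{remark}
The argument does not depend on whether the weight $t$ of a sheaf is kept as a separate grading or is folded into the homological degree, as it is here. The map $x_1$ is a function of weight $q$, and each of the other two maps spans the space of morphisms of its degree.
\end{remark}

\end{document}
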